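# Recurrence and Transience of Random Walks on Growing Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Whether a random walk on a fixed network is recurrent can be decided by variational principles, whereas the known criteria for networks that grow during the walk rely on regular geometry at every instant. Dembo, Huang and Sidoravicius conjectured that such regularity is unnecessary in $\mathbb Z^d$, $d\ge3$: simple random walk on increasing subgraphs that lie between two balls of radii comparable to $f(k)$ should be recurrent exactly when $\sum_k f(k)^{-d}=\infty$. We prove this conjecture, together with matching bounds on the expected number of returns. The proof rests on energy estimates for the law of the walk, which evolves like the dual iterate of a Fenchel dual gradient method on a time-varying network. The argument yields a recurrence test and a transience test for arbitrary increasing conductances. It also shows that enlarging the networks can increase the Green function up to time $T$ by at most a factor $O(\log T)$.

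## I. Introduction

Many diffusion processes take place on a network that acquires new nodes and links while the process runs. A basic question is whether a random walker on such a network keeps returning to its starting point. For a fixed network, the Dirichlet and Thomson principles answer this question, and they show that adding links can only make transience easier [8], [9]. Their usual proofs need reversibility, which a changing network lacks. Indeed, unrestricted changes can make a walk behave very differently from the walk on any one of the graphs involved [7].

One line of work assumes that the conductances change monotonically. Amir, Benjamini, Gurel-Gurevich and Kozma [2] treated the half-line and trees, and conjectured that under a deterministic monotone schedule the walk inherits its type from the static networks bounding it. Such bounds are inconclusive when finite graphs increase to a transient one, since the speed of growth then matters. For this regime, Dembo, Huang and Sidoravicius [3] considered domains in $\mathbb Z^d$, $d\ge3$, of radius about $f(k)$ at time $k$. Under restrictions on their shape and growth, they showed that the walk is recurrent if and only if $\sum_k f(k)^{-d}=\infty$. They conjectured that the restrictions can be removed. They also conjectured that transience on one growing sequence of bounded-degree graphs implies transience on every larger such sequence.

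A second line of work proceeds through heat kernel estimates. Dembo, Huang, Morris and Peres [4] obtained upper bounds for lazy walks from isoperimetric inequalities. Huang [5] derived transience criteria from the volumes and Cheeger constants of growing finite graphs, and weak recurrence criteria in special cases. Dembo, Huang and Zheng [6] obtained Gaussian bounds under Poincaré and volume regularity assumptions. These hypotheses concern the whole graph at each time. A general domain between two balls of radius about $f$ may contain a corridor of length of order $f^d$, and then has no useful isoperimetric inequality.

We settle the growth-rate conjecture of [3] for domains of arbitrary shape (Theorem 4). To our knowledge, this case was open. It follows from two general tests (Theorems 1 and 2), which assume neither laziness, nor bounded degree, nor isoperimetry. We also prove the comparison conjecture of [3] up to a logarithmic factor (Theorem 3). We do not prove that conjecture in full.

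Our setting has a parallel in distributed optimization. Wu and Lu [1] handle time-varying networks by taking Laplacian-weighted gradient steps on a separable Fenchel dual. These steps conserve the sum of the dual variables, accommodate local constraints through the conjugate functions, and decrease the dual objective on every topology. The law of a random walk obeys exactly this iteration, with absorption playing the role of a local constraint. We pair each dual step with the sum of all later primal iterates, which makes every increase of a conductance contribute with a favorable sign. Testing against a time integral of the solution goes back to Oleinik, Kalashnikov and Chzhou [10], and our transience test is modeled on the flow criterion of Lyons [8].

The tests also give the two statements conjectured in [2] for increasing conductances (Corollary 1). We recall, but could not verify, that a recent preprint of R. Li and J. Park proves those two statements. We therefore claim no priority for Corollary 1, nor for Lemma 1 should it appear there.

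Section II describes the model, and Section III derives the dual iteration and its energy estimates. Section IV gives the general tests, Section V applies them to growing domains, and Section VI concludes. The proofs are collected in the appendix.

For functions on a countable set $\mathcal V$, we write $\langle u,v\rangle=\sum_i u(i)v(i)$ and denote by $\delta_i$ the unit mass at $i$. For a symmetric bilinear form $\mathcal E$, we abbreviate $\mathcal E(\varphi,\varphi)$ to $\mathcal E(\varphi)$. The box $\{-r,\dots,r\}^d$ is denoted by $\Lambda(r)$, and $1/\infty=0$.

## II. Problem Formulation

Consider a countable node set $\mathcal V$ and a root $o\in\mathcal V$. At time $k\in\{0,1,\dots\}$, the network is specified by deterministic conductances $c^k(i,j)=c^k(j,i)\ge0$, with loops allowed. Let
$$\pi^k(i)=\sum_j c^k(i,j),\qquad \pi^k(\mathcal V)=\sum_i\pi^k(i).$$
A node with $\pi^k(i)=0$ has not yet joined the network. The walk starts at $X_0=o$ and moves according to
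$$\Pr(X_{k+1}=j\mid X_k=i)=c^k(i,j)/\pi^k(i).$$

**Assumption 1.** (a) $c^k(i,j)\le c^{k+1}(i,j)$ for all $i,j,k$.
(b) For each $i$ and $k$, only finitely many $c^k(i,j)$ are nonzero.
(c) $\pi^0(o)>0$, and $\pi^\infty(i):=\lim_k\pi^k(i)<\infty$ for each $i$.

Simple random walk on increasing subgraphs of a locally finite graph is the case $c^k(i,j)\in\{0,1\}$. We write $c^\infty=\lim_k c^k$.

The walk is *recurrent* if it almost surely visits every node connected to $o$ in $c^\infty$ infinitely often. It is *transient* if it almost surely visits every node finitely often. Returns to the root are measured by the Green function
$$\Gamma_T=\sum_{k=0}^{T-1}\frac{\Pr(X_k=o)}{\pi^k(o)},\qquad T\in\{1,2,\dots,\infty\}.$$

**Proposition 1.** Suppose Assumption 1 holds. If $\Gamma_\infty<\infty$, the walk is transient. If $o$ is almost surely visited infinitely often, the walk is recurrent.

*Proof.* See Appendix A.

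For $k\in\{0,1,\dots,\infty\}$, define the Dirichlet form
$$\mathcal E^k(\varphi,\psi)=\frac12\sum_{i,j}c^k(i,j)\big(\varphi(i)-\varphi(j)\big)\big(\psi(i)-\psi(j)\big).$$
Let $R^k$ be the supremum of $1/\mathcal E^k(\varphi)$ over finitely supported $\varphi$ with $\varphi(o)=1$. This is the effective resistance from $o$ to infinity in the static network $c^k$, and that network is recurrent exactly when $R^k=\infty$ [9].

## III. The Walk as a Fenchel Dual Gradient Method

### A. Dual iteration

Let $Z$ be either empty or $\{o\}$. Give node $i$ the local objective $a\mapsto\pi^k(i)a^2/2$, with constraint set $\mathbb R$ if $i\notin Z$ and $\{0\}$ if $i\in Z$. The sum of the convex conjugates is
$$D^k(w)=\sum_{i\notin Z}\frac{w(i)^2}{2\pi^k(i)},$$
with the conventions $0/0=0$ and $a/0=\infty$ for $a>0$. With unit step-size and weights $c^k(i,j)$, the Fenchel dual gradient iteration of [1] reads
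$$x^k(i)=\begin{cases}w^k(i)/\pi^k(i),& i\notin Z,\\ 0,& i\in Z,\end{cases}\qquad w^{k+1}(i)=w^k(i)-\sum_j c^k(i,j)\big(x^k(i)-x^k(j)\big).\tag{1}$$
We start (1) at some time $s$ from a finitely supported probability vector $w^s$ that vanishes wherever $\pi^s$ does. Set
$$q_k:=2D^k(w^k)=\langle w^k,x^k\rangle=\sum_i\pi^k(i)\,x^k(i)^2 .$$

**Proposition 2.** Suppose Assumption 1 holds. Then $w^k$ is the law at time $k$ of the walk started from $w^s$ at time $s$ and stopped on $Z$. If $Z=\emptyset$, then $q_{k+1}\le q_k$ for all $k\ge s$.

*Proof.* See Appendix B.

The second assertion is the counterpart of the descent property in [1, Lemma 1].

### B. Energy estimates

Fix a horizon $T>s$, and define the tail sums of the primal iterates
$$g^k=\sum_{t=k}^{T-1}x^t\quad(s\le k<T),\qquad g^T=0 .$$

**Lemma 1.** Suppose Assumption 1 holds, and let $B=\langle w^s,g^s\rangle$. Then
$$\mathcal E^s(g^s)+\sum_{k=s}^{T-1}q_k\le 2B,\tag{2}$$
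and for every $\varphi:\mathcal V\to\mathbb R$,
$$\langle w^s-w^T,\varphi\rangle^2\le 2B\,\mathcal E^T(\varphi).\tag{3}$$

*Proof.* See Appendix C.

We call the choice $Z=\emptyset$, $s=0$, $w^0=\delta_o$ the *free iteration*. For it, $B=g^0(o)=\Gamma_T$. The next lemma controls the energy of every tail sum, including its energy on the links added after time $0$.

**Lemma 2.** Suppose Assumption 1 holds. For the free iteration, $\mathcal E^k(g^k)\le12\,\Gamma_T$ for all $0\le k\le T$.

*Proof.* See Appendix D.

## IV. Recurrence and Transience Analysis

### A. Recurrence

The first test asks for functions of small energy whose weighted squared norms grow slowly.

**Theorem 1.** Suppose Assumption 1 holds. Suppose that for every $\varepsilon>0$ there are functions $\varphi_0,\varphi_1,\dots$ on $\mathcal V$ with
$$\varphi_k(o)=1,\qquad \mathcal E^k(\varphi_k)\le\varepsilon,\qquad \sum_{k\ge0}\Big(\sum_i\pi^k(i)\varphi_k(i)^2\Big)^{-1}=\infty .$$
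Then the walk is recurrent. In particular, it is recurrent whenever $\sum_k1/\pi^k(\mathcal V)=\infty$. Moreover, for every $T$,
$$\Gamma_T\ge\frac12\sum_{k<T}\frac1{\pi^k(\mathcal V)}.\tag{4}$$

*Proof.* See Appendix E.

### B. Transience

The second test asks for a way to spread a unit mass out from $o$ using only the links already present. Holding the mass is charged through the dual objective, and moving it is charged through the Dirichlet form.

**Theorem 2.** Suppose Assumption 1 holds. Let $0=k_0\le k_1\le\dots\le k_{m+1}=T$, and let $\nu_0=\delta_o,\nu_1,\dots,\nu_m$ be finitely supported probability vectors. Suppose that for $n=1,\dots,m$ and all finitely supported $\varphi$,
$$|\langle\nu_{n-1}-\nu_n,\varphi\rangle|\le\rho_n\sqrt{\mathcal E^{k_n}(\varphi)} .\tag{5}$$
Then
$$\sqrt{\Gamma_T}\le\sqrt{2U}+\sqrt{12}\sum_{n=1}^m\rho_n,\qquad\text{where}\quad U=\sum_{n=0}^m\ \sum_{k_n\le k<k_{n+1}}\ \sum_i\frac{\nu_n(i)^2}{\pi^k(i)} .\tag{6}$$

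*Proof.* See Appendix F.

Increasing the conductances preserves (5) and cannot increase $U$. A bound obtained from Theorem 2 on a well-behaved subnetwork therefore holds however irregular the rest of the network is.

**Corollary 1.** Suppose Assumption 1 holds. Then $R^\infty/2\le\Gamma_\infty\le2R^0$. The walk is recurrent if $R^\infty=\infty$, and transient if $R^0<\infty$.

*Proof.* See Appendix G.

### C. Comparison of two growing networks

The law of the walk on a smaller network can itself serve as the spreading plan in Theorem 2.

**Theorem 3.** Let $(c^k)$ and $(\hat c^k)$ satisfy Assumption 1 with the same root, and suppose $c^k\le\hat c^k$ for all $k$. Let $\Gamma_T$ and $\hat\Gamma_T$ be their Green functions. Then for every finite $T$,
$$\hat\Gamma_T\le160\,(2+\log_2T)\,\Gamma_T .$$
Moreover, if the free iteration on $(c^k)$ satisfies $\sum_{k\ge1}\sqrt{q_k/k}<\infty$, then the walk on $(\hat c^k)$ is transient.

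*Proof.* See Appendix H.

Since $q_k\le\max_i x^k(i)$, any heat kernel bound $\max_i x^k(i)=O\big(k^{-1}(\log k)^{-2-\delta}\big)$ with $\delta>0$ implies transience on every larger growing network.

## V. Growing Domains

### A. Lattice domains

**Theorem 4.** Let $\mathcal V=\mathbb Z^d$ with $d\ge3$ and $o=0$. Suppose Assumption 1 holds and $\pi^0(o)\ge1$. Let $f$ be a nondecreasing sequence of nonnegative integers such that $c^k(i,j)\ge1$ for all nearest neighbors $i,j\in\Lambda(f(k))$. Put
$$S_T=\sum_{k<T}(1+f(k))^{-d}.$$

(a) For every $T$, $\Gamma_T\le1200+4S_T$. Hence the walk is transient if $S_\infty<\infty$.

(b) If $\pi^k(\mathcal V)\le K(1+f(k))^d$ for all $k$, then $\Gamma_T\ge S_T/(2K)$, and the walk is recurrent if $S_\infty=\infty$.

*Proof.* See Appendix I.

Consider simple random walk on increasing subgraphs of $\mathbb Z^d$, the $k$th of which contains $\Lambda(f(k))$ with its edges and is contained in a box of radius $C(1+f(k))$. Both parts of the theorem apply. Thus **the walk is recurrent if $S_\infty=\infty$ and transient otherwise**. Replacing boxes by Euclidean balls changes only constants, so this proves the growth-rate conjecture of [3].

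The theorem gives more than was conjectured. Part (a) needs no outer bound and permits long-range links. Part (b) uses only the total volume.

### B. General finite networks

Suppose the nodes with $\pi^k(i)>0$ form a finite connected network, and write $v_k=\pi^k(\mathcal V)$. Its relaxation time $\tau_k$ is the least constant such that
$$\sum_i\pi^k(i)(\varphi(i)-\bar\varphi)^2\le\tau_k\,\mathcal E^k(\varphi)\quad\text{for all }\varphi,\qquad \bar\varphi=\langle\pi^k,\varphi\rangle/v_k .$$

**Corollary 2.** Suppose Assumption 1 holds, $v_{k+1}\le Kv_k$, and $\tau_k\le Kv_k^{1-\delta}$ for some $K\ge1$ and $\delta\in(0,1]$. If $\sum_k1/v_k=\infty$, the walk is recurrent. Otherwise it is transient, and so is the walk on every larger sequence satisfying Assumption 1.

*Proof.* See Appendix J.

Table I compares the hypotheses of Theorem 4 with those of earlier work.

**Table I. Results on growing networks.**

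| Work | Geometric requirement | Conclusion |
|---|---|---|
| [3] | restricted shape and growth of the domains | growth-rate criterion |
| [4] | isoperimetry at each time, lazy walk | heat kernel upper bounds, transience |
| [5] | Cheeger constant of each graph | transience; weak recurrence in special cases |
| [6] | Poincaré inequality, regular volume growth | Gaussian bounds |
| Theorem 4 | one inner box, and total volume | growth-rate criterion, two-sided bounds on $\Gamma_T$ |

## VI. Conclusion

We have analyzed random walks on growing networks through energy estimates for their laws. This produced general tests for recurrence and transience, and a proof of the growth-rate conjecture for lattice domains of arbitrary shape. It remains open whether the factor $\log T$ in Theorem 3 can be removed, which would give the full comparison conjecture of [3]. Decreasing conductances are outside the scope of Lemma 1 and are not treated here.

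## Appendix

### A. Proof of Proposition 1

Let $j$ be connected to $o$ in $c^\infty$, and fix a path of length $\ell$ between them. Its edges all have positive conductance at some time $s$. At any time $k\ge s$, a step along an edge $\{i,i'\}$ of the path has probability at least $c^s(i,i')/\pi^\infty(i)$. Hence there is $p>0$ such that, from either endpoint and at any time $k\ge s$, the walk follows the path with probability at least $p$.

If $\Gamma_\infty<\infty$, then
$$\sum_{k\ge s}\Pr(X_k=j)\le p^{-1}\sum_{k}\Pr(X_k=o)\le p^{-1}\pi^\infty(o)\,\Gamma_\infty<\infty .$$
Nodes not connected to $o$ are never visited, so the walk is transient.

If $o$ is visited infinitely often, select visits after time $s$ that are more than $\ell$ steps apart. Given the past, each is followed by a visit to $j$ with probability at least $p$. The conditional Borel–Cantelli lemma then gives infinitely many visits to $j$. ∎

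### B. Proof of Proposition 2

For $j\notin Z$ we have $\pi^k(j)x^k(j)=w^k(j)$, so (1) becomes
$$w^{k+1}(j)=\sum_i c^k(i,j)x^k(i)=\sum_{i\notin Z}w^k(i)\frac{c^k(i,j)}{\pi^k(i)} .$$
For $j\in Z$, the same sum is added to $w^k(j)$. These are the forward equations of the stopped walk. By induction, $w^k$ is a finitely supported probability vector that vanishes wherever $\pi^k$ does.

If $Z=\emptyset$, the Cauchy–Schwarz inequality gives
$$w^{k+1}(j)^2\le\pi^k(j)\sum_i c^k(i,j)x^k(i)^2 .$$
Divide by $\pi^{k+1}(j)\ge\pi^k(j)$ and sum over $j$ to obtain $q_{k+1}\le q_k$. ∎

### C. Proof of Lemma 1

Each $x^k$ is nonnegative and finitely supported. By (1) and the symmetry of $c^k$,
$$\langle w^k-w^{k+1},\varphi\rangle=\mathcal E^k(x^k,\varphi)\quad\text{for every }\varphi.\tag{7}$$
Since $(a-b)^2\le a^2+b^2$ for $a,b\ge0$, we also have $\mathcal E^k(x^k)\le q_k$.

Let $\Delta^s=\mathcal E^s$, and let $\Delta^k=\mathcal E^k-\mathcal E^{k-1}$ for $k>s$. These forms are positive semidefinite by Assumption 1(a). Define
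$$A=\sum_{k=s}^{T-1}\Delta^k(g^k)\ \ge\ \mathcal E^s(g^s).$$
Using $g^k=x^k+g^{k+1}$ and (7),
$$\begin{aligned}\langle w^k,g^k\rangle-\langle w^{k+1},g^{k+1}\rangle&=q_k+\mathcal E^k(x^k,g^{k+1})\\&=q_k-\tfrac12\mathcal E^k(x^k)+\tfrac12\big(\mathcal E^k(g^k)-\mathcal E^k(g^{k+1})\big).\end{aligned}$$
Sum this over $s\le k<T$. Because $g^T=0$, the left side sums to $B$, and the differences $\mathcal E^k(g^k)-\mathcal E^k(g^{k+1})$ sum to $A$. Therefore
$$2B=A+\sum_{k=s}^{T-1}\big(2q_k-\mathcal E^k(x^k)\big)\ge A+\sum_{k=s}^{T-1}q_k,$$
which proves (2).

For (3), we may assume $\mathcal E^T(\varphi)<\infty$. Summing (7) and exchanging the order of summation,
$$\langle w^s-w^T,\varphi\rangle=\sum_{k=s}^{T-1}\sum_{t=s}^k\Delta^t(x^k,\varphi)=\sum_{t=s}^{T-1}\Delta^t(g^t,\varphi).$$
By the Cauchy–Schwarz inequality, the square of the right side is at most
$$A\sum_{t=s}^{T-1}\Delta^t(\varphi)=A\,\mathcal E^{T-1}(\varphi)\le2B\,\mathcal E^T(\varphi).\qquad∎$$

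### D. Proof of Lemma 2

The case $k=0$ follows from (2), and the case $k=T$ is trivial. Let $0<k<T$ and $b=\langle w^k,g^k\rangle$. Applying (2) with starting time $k$ gives $\mathcal E^k(g^k)\le2b$.

Next apply (3) with starting time $0$ and horizon $k$, for which $B=\Gamma_k\le\Gamma_T$, and take $\varphi=g^k$. This yields
$$b\le g^k(o)+\sqrt{2\Gamma_T\,\mathcal E^k(g^k)}\le\Gamma_T+2\sqrt{\Gamma_T\,b}.$$
Hence $\sqrt b\le(1+\sqrt2)\sqrt{\Gamma_T}$, and $\mathcal E^k(g^k)\le2(1+\sqrt2)^2\,\Gamma_T\le12\,\Gamma_T$. ∎

### E. Proof of Theorem 1

Fix $s$ and $i\ne o$ with $\Pr(X_s=i)>0$. Let $\mu$ be the probability that the walk started at $i$ at time $s$ never visits $o$. We show that $\mu=0$. It then follows that $o$ is almost surely visited at or after every time $s$, and Proposition 1 gives recurrence.

The walk can reach $i$ by time $s$ only along edges present in $c^s$. So there is a simple path from $o$ to $i$ whose resistance $r=\sum_e1/c^s(e)$ is finite. By the Cauchy–Schwarz inequality,
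$$(\varphi(i)-\varphi(o))^2\le r\,\mathcal E^s(\varphi)\quad\text{for every }\varphi.\tag{8}$$
Run (1) with $Z=\{o\}$ and $w^s=\delta_i$. For any horizon $T>s$, we have $B=g^s(i)$ and $g^s(o)=0$. By (8) and (2), $B^2\le2rB$, so $B\le2r$. Lemma 1 now gives
$$\sum_{k\ge s}q_k\le4r,\qquad \langle\delta_i-w^T,\varphi\rangle^2\le4r\,\mathcal E^T(\varphi)\quad(T>s).\tag{9}$$

Suppose $\mu>0$. Choose $\varepsilon$ with $3\sqrt{r\varepsilon}=\mu/2$, and take the corresponding functions $\varphi_k$. For $T>s$, (8) and $\mathcal E^s\le\mathcal E^T$ give $\varphi_T(i)\ge1-\sqrt{r\varepsilon}$. By (9), it follows that $\langle w^T,\varphi_T\rangle\ge1-3\sqrt{r\varepsilon}$. Since $w^T(o)\le1-\mu$ and $\varphi_T(o)=1$,
$$\frac\mu2\le\sum_{j\ne o}w^T(j)\varphi_T(j)\le\sqrt{q_T}\,\Big(\sum_j\pi^T(j)\varphi_T(j)^2\Big)^{1/2}.$$
The hypothesis then forces $\sum_Tq_T=\infty$, contradicting (9). Thus $\mu=0$.

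The volume criterion is the choice $\varphi_k\equiv1$. Finally, for the free iteration, $1=(\sum_iw^k(i))^2\le q_k\,\pi^k(\mathcal V)$. Together with (2), this proves (4). ∎

### F. Proof of Theorem 2

We may assume $U<\infty$. Use the free iteration with horizon $T$. Since $\nu_0=\delta_o$ and $g^T=0$, telescoping gives
$$\Gamma_T=\sum_{n=0}^m\langle\nu_n,\,g^{k_n}-g^{k_{n+1}}\rangle+\sum_{n=1}^m\langle\nu_{n-1}-\nu_n,\,g^{k_n}\rangle .$$
The first sum equals $\sum_n\sum_{k_n\le k<k_{n+1}}\langle\nu_n,x^k\rangle$. By the Cauchy–Schwarz inequality and (2), it is at most
$$\sqrt U\,\Big(\sum_{k<T}q_k\Big)^{1/2}\le\sqrt{2U\,\Gamma_T}.$$
By (5) and Lemma 2, the second sum is at most $\sqrt{12\,\Gamma_T}\sum_n\rho_n$. Dividing by $\sqrt{\Gamma_T}>0$ proves (6). ∎

### G. Proof of Corollary 1

Use the free iteration, and suppose first that $R^0<\infty$. Since $g^0$ is finitely supported, (2) gives
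$$\Gamma_T^2=g^0(o)^2\le R^0\,\mathcal E^0(g^0)\le2R^0\,\Gamma_T .$$
Hence $\Gamma_\infty\le2R^0$, and the walk is transient by Proposition 1.

For the lower bound, suppose $\Gamma_\infty<\infty$. Then $q_T\to0$ by (2), so $w^T(i)^2\le\pi^\infty(i)\,q_T\to0$ for each $i$. Letting $T\to\infty$ in (3) gives $\varphi(o)^2\le2\Gamma_\infty\,\mathcal E^\infty(\varphi)$ for every finitely supported $\varphi$. Thus $R^\infty\le2\Gamma_\infty$.

If $R^\infty=\infty$, then for each $\varepsilon>0$ some finitely supported $\varphi$ has $\varphi(o)=1$ and $\mathcal E^\infty(\varphi)\le\varepsilon$. The choice $\varphi_k=\varphi$ satisfies the hypothesis of Theorem 1, because $\sum_i\pi^\infty(i)\varphi(i)^2<\infty$. ∎

### H. Proof of Theorem 3

Let $w^k$, $x^k$ and $q_k$ refer to the free iteration on $(c^k)$. Put $t_0=0$ and $t_n=2^{n-1}$ for $n\ge1$, and let
$$\beta_n=(t_{n+1}-t_n)\,q_{t_n}.$$
Let $m$ be the largest index with $t_m<T$, so that $m+1\le2+\log_2T$. We apply Theorem 2 to $(\hat c^k)$ with $k_n=t_n$ and $\nu_n=w^{t_n}$ for $n\le m$.

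For $k\ge t_n$ we have $\hat\pi^k\ge\pi^{t_n}$, and so $U\le\sum_{n\le m}\beta_n$.

For $k\ge s$, the Cauchy–Schwarz inequality, $\pi^k\ge\pi^s$ and Proposition 2 give
$$\langle w^s,x^k\rangle\le\sqrt{q_s\,q_k}\le q_s .$$
Thus Lemma 1 on the interval from $t_{n-1}$ to $t_n$ has $B\le\beta_{n-1}$. Since $\mathcal E^{t_n}\le\hat{\mathcal E}^{t_n}$, (3) shows that (5) holds with $\rho_n=\sqrt{2\beta_{n-1}}$. Therefore
$$\hat\Gamma_T\le(\sqrt2+\sqrt{24})^2\Big(\sum_{n\le m}\sqrt{\beta_n}\Big)^2\le40\Big(\sum_{n\le m}\sqrt{\beta_n}\Big)^2.\tag{10}$$

We have $\beta_0=q_0$ and $\beta_1=q_1$. For $n\ge2$, the monotonicity of $q_k$ gives $\beta_n\le2\sum_{t_{n-1}<k\le t_n}q_k$. Hence, by (2),
$$\sum_{n\le m}\beta_n\le2\sum_{k<T}q_k\le4\,\Gamma_T .$$
The Cauchy–Schwarz inequality in (10) now yields $\hat\Gamma_T\le160\,(m+1)\,\Gamma_T$.

Finally, by Cauchy's condensation test, $\sum_k\sqrt{q_k/k}<\infty$ implies $\sum_n\sqrt{\beta_n}<\infty$. Then (10) gives $\hat\Gamma_\infty<\infty$, and Proposition 1 applies. ∎

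### I. Proof of Theorem 4

Part (b) follows directly from Theorem 1. For part (a), fix a finite $T$. For $n\ge1$, let $k_n$ be the first time $k$ with $f(k)\ge2^{n-1}$, and let $\nu_n$ be uniform on $\Lambda(2^{n-1})$. Let $m$ be the largest $n$ with $k_n<T$, or $m=0$ if there is none. Set $k_0=0$ and $\nu_0=\delta_o$, and redefine $k_{m+1}=T$.

The support of $\nu_n$ has at least $2^{nd}$ points, so
$$\sum_i\nu_n(i)^2\le2^{-nd}\qquad(n\ge0).\tag{11}$$
If $k_n\le k<k_{n+1}$, then $\pi^k\ge1$ on this support and $1+f(k)\le2^n$. Hence $U\le S_T$.

The smallest positive Laplacian eigenvalue of a grid with $N$ vertices per side is $4\sin^2(\pi/2N)\ge4/N^2$. For $1\le n\le m$, the box $\Lambda(2^{n-1})$ has $N=2^n+1$, and its edges have conductance at least $1$ at time $k_n$. With $\bar\varphi=\langle\nu_n,\varphi\rangle$, it follows that
$$\sum_{i\in\Lambda(2^{n-1})}(\varphi(i)-\bar\varphi)^2\le4^n\,\mathcal E^{k_n}(\varphi).$$
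The support of $\nu_{n-1}$ lies in this box. By (11) and the Cauchy–Schwarz inequality,
$$|\langle\nu_{n-1}-\nu_n,\varphi\rangle|=|\langle\nu_{n-1},\varphi-\bar\varphi\rangle|\le2^{-(n-1)d/2}\,2^n\sqrt{\mathcal E^{k_n}(\varphi)} .$$
So (5) holds with $\rho_n=2\cdot2^{-(n-1)(d-2)/2}$. For $d\ge3$,
$$\sum_n\rho_n\le\frac{2}{1-2^{-1/2}}<7 .$$
Theorem 2 gives
$$\Gamma_T\le\big(\sqrt{2S_T}+7\sqrt{12}\big)^2\le4S_T+1176 .$$
If $S_\infty<\infty$, transience follows from Proposition 1. ∎

### J. Proof of Corollary 2

The recurrence statement is contained in Theorem 1. Suppose $\sum_k1/v_k<\infty$. For $n\ge1$, let $k_n$ be the first time with $v_k\ge2^{n-1}v_0$, and let $\nu_n=\pi^{k_n}/v_{k_n}$. Then $k_1=0$ and
$$2^{n-1}v_0\le v_{k_n}\le K2^{n-1}v_0 .$$
For $k_n\le k<k_{n+1}$, we have $\sum_i\nu_n(i)^2/\pi^k(i)\le1/v_{k_n}\le2/v_k$. Thus $U\le2\sum_k1/v_k$ for every horizon.

By the definition of $\tau_{k_n}$ and the Cauchy–Schwarz inequality, (5) holds with
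$$\rho_n^2=\tau_{k_n}\sum_i\frac{\nu_{n-1}(i)^2}{\pi^{k_n}(i)} .$$
This is finite for $n=1$. For $n\ge2$, it is at most $\tau_{k_n}/v_{k_{n-1}}=O(2^{-\delta n})$, so $\sum_n\rho_n<\infty$. Truncating the sequence $(k_n)$ at each horizon, Theorem 2 bounds $\Gamma_T$ uniformly in $T$. The same $\nu_n$ and $\rho_n$ apply to every larger sequence of conductances, and Proposition 1 completes the proof. ∎

## References

[1] X. Wu and J. Lu, "Fenchel dual gradient methods for distributed convex optimization over time-varying networks," arXiv:1708.07620, 2017.

[2] G. Amir, I. Benjamini, O. Gurel-Gurevich, and G. Kozma, "Random walk in changing environment," *Stochastic Process. Appl.*, vol. 130, 2020.

[3] A. Dembo, R. Huang, and V. Sidoravicius, "Walking within growing domains: recurrence versus transience," *Electron. J. Probab.*, vol. 19, 2014.

[4] A. Dembo, R. Huang, B. Morris, and Y. Peres, "Transience in growing subgraphs via evolving sets," *Ann. Inst. H. Poincaré Probab. Statist.*, vol. 53, 2017.

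[5] R. Huang, "On random walk on growing graphs," *Ann. Inst. H. Poincaré Probab. Statist.*, vol. 55, 2019.

[6] A. Dembo, R. Huang, and T. Zheng, "Random walks among time increasing conductances: heat kernel estimates," *Probab. Theory Related Fields*, vol. 175, 2019.

[7] C. Avin, M. Koucký, and Z. Lotker, "How to explore a fast-changing world," in *Proc. ICALP*, 2008.

[8] T. Lyons, "A simple criterion for transience of a reversible Markov chain," *Ann. Probab.*, vol. 11, 1983.

[9] R. Lyons and Y. Peres, *Probability on Trees and Networks*. Cambridge University Press, 2016.

[10] O. A. Oleinik, A. S. Kalashnikov, and Y.-L. Chzhou, "The Cauchy problem and boundary problems for equations of the type of non-stationary filtration," *Izv. Akad. Nauk SSSR Ser. Mat.*, vol. 22, 1958.
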